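# Spectral synthesis is not preserved by unions or products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every non-discrete locally compact abelian group contains two compact sets of spectral synthesis whose union is not a set of synthesis. In particular, a set of synthesis need not be a Ditkin set. Every such group also contains a compact set of synthesis whose Cartesian square fails synthesis. We deduce that the tensor product formula fails for commutative subspace lattice algebras. All the examples come from one construction, which realises an arbitrary biorthogonal system in a Banach space by divided differences of measures on the Cantor group.

## 1. Introduction

Let $G$ be a locally compact abelian group with Fourier algebra $A(G)$, and let $E\subseteq G$ be closed. Write $I(E)$ for the ideal of functions vanishing on $E$, $j(E)$ for the ideal of functions with compact support disjoint from $E$, and $J(E)=\overline{j(E)}$. The set $E$ is a *set of synthesis* if $I(E)=J(E)$. It is a *Ditkin set* if $u\in\overline{u\,j(E)}$ for every $u\in I(E)$.

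We consider four problems.

* **Union problem.** Is the union of two sets of synthesis a set of synthesis?
* **Ditkin set problem** (the C-set–S-set problem). Is every set of synthesis a Ditkin set?
* **Product problem.** Is the Cartesian product of two sets of synthesis a set of synthesis?
* **CSL tensor product problem.** Is $\operatorname{Alg}\mathcal L_1\,\bar\otimes\operatorname{Alg}\mathcal L_2=\operatorname{Alg}(\mathcal L_1\otimes\mathcal L_2)$ for all commutative subspace lattices? Here $\bar\otimes$ denotes the weak\* closed span of the elementary tensors.

### Previous results

The union problem goes back to Herz and Reiter. It and the Ditkin set problem are recorded as open in the recent paper of Ludwig and Turowska [LuT].

The union is known to be of synthesis when one of the two sets, or their intersection, is a Ditkin set (see [ST, §7]). There are local refinements by Saeki [Sa] and by Muraleedharan and Parthasarathy [MP]. Positive results also hold when one set has finite width (Eleftherakis and Todorov, see [ET]) and when both are strongly spectral [LuT]. Atzmon [At] gave a counterexample in a regular semisimple Banach algebra due to Mirkil, which is not a Fourier algebra.

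The product problem is studied in [ET], where it is answered positively when one factor has finite width. The tensor product formula holds for nests [GHL], and when one of the lattices has finite width [HK]. Kraus [Kr] showed that it fails for general reflexive algebras. The related question of whether every weak\* closed masa-bimodule has Kraus's slice map property $S_\sigma$ is recorded as open in [ET].

### New results

All four problems have negative answers.

**Theorem A.** *Let $G$ be a non-discrete locally compact abelian group, for example $\mathbb T$ or $\mathbb R$.*

1. *There are compact sets of synthesis $F_1,F_2\subseteq G$ such that $F_1\cup F_2$ is not a set of synthesis. Neither $F_1$ nor $F_2$ is a Ditkin set.*
2. *Let $\mathcal F$ be any family of non-empty subsets of $\{1,\dots,n\}$. There are compact sets $F_1,\dots,F_n\subseteq G$ such that, for non-empty $M\subseteq\{1,\dots,n\}$, the set $\bigcup_{j\in M}F_j$ fails synthesis exactly when $M\in\mathcal F$.*
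3. *There is a compact set of synthesis $F\subseteq G$ such that $F\times F$ is not a set of synthesis in $G\times G$.*

Corollary 7 extends this to all non-discrete locally compact groups.

**Theorem B.** *Operator synthesis is preserved neither by unions nor by products of two sets. There is a weak\* closed masa-bimodule without property $S_\sigma$. There is a commutative subspace lattice $\mathcal L$ on a separable Hilbert space with*
$$\operatorname{Alg}\mathcal L\,\bar\otimes\operatorname{Alg}\mathcal L\neq\operatorname{Alg}(\mathcal L\otimes\mathcal L).$$

### Method

A link between closability and synthesis appears in the work of Shulman, Todorov and Turowska [STT]. They control the closability of a multiplier by the minimal and maximal bimodules on its singular set. They then use a failure of synthesis to build a non-closable quotient of two multipliers (see their Theorem 5.4 and the last example of their §7).

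A similar link holds here. We start from a biorthogonal system and build a set which is of synthesis exactly when an operator of division by small numbers $h_k$ is closable (Remark 3). The main estimate shows that a vector-valued divided difference is bounded on the Fourier algebra.

Differentiating measures on level sets is the idea behind the counterexamples to synthesis of Schwartz and Malliavin (see [Ru, Ch. 7]). Using difference quotients on finite groups lets us prove synthesis as well as disprove it. We pass from the Cantor group to other groups by Varopoulos's tensor method [Va].

## 2. Preliminaries

Let $\mathbb D=\{\pm1\}^{\mathbb N}$, written multiplicatively, where $\mathbb N=\{1,2,\dots\}$. The algebra $A(\mathbb D)$ is the $\ell^1$-span of the characters. Its *polynomials*, the finite linear combinations of characters, are exactly the locally constant functions. For closed $E\subseteq\mathbb D$,
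$$J(E)=\text{the closure of the set of polynomials vanishing on }E. \tag{1}$$
Indeed, such a polynomial vanishes near $E$. Conversely, $u\in j(E)$ vanishes on a clopen set $U\supseteq E$, and if polynomials $p_n$ tend to $u$, then so do $1_{U^c}p_n$.

Complex conjugation preserves $I(E)$ and $J(E)$, so synthesis can be tested on real-valued functions. The characters of $\mathbb D$ are real, and **in Sections 2–4 all scalars are real**.

For $N$ a positive multiple of $4$, put
$$H_N=\Big\{s\in\{\pm1\}^N:\prod_j s_j=1\Big\},\qquad m(s)=\frac1N\sum_j s_j .$$
Each character of $H_N$ has the form $\prod_{j\in B}s_j$, with $B$ determined up to complementation. Its *degree* is $\min(|B|,N-|B|)$.

Call $N$ *admissible* for a rational $t\in(-1,1)$ if $N(1-t)/4$ is an integer. The slice $\{m=t\}\subseteq H_N$ is then a single orbit of the symmetric group $\operatorname{Sym}(N)$. Let $\sigma_{N,t}$ be its uniform probability measure. The integral of a character against $\sigma_{N,t}$ depends only on its degree $d$, and we denote it by $\kappa_{N,d}(t)$. Thus
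$$\kappa_{N,0}(t)=1,\qquad \kappa_{N,1}(t)=t,\qquad |\kappa_{N,d}(t)|\le1 .$$
These are normalised Krawtchouk polynomials. We need one elementary estimate for them.

**Lemma 1.** *For rational $t\in(-1,1)$, as $N\to\infty$ through admissible values,*
$$\limsup_N\ \max_{2\le d\le N/2}|\kappa_{N,d}(t)|\le t^2 .$$

*Proof.* Under $\sigma_{N,t}$, any fixed number of coordinates converges in law to independent signs of mean $t$. Hence $\kappa_{N,d}(t)\to t^d$ for fixed $d$.

Fix $p\geq2$. For $p\le d\le N/2$, expanding the product gives
$$|\kappa_{N,d}(t)|=\Big|\int\prod_{j=1}^d\frac{s_{2j-1}+s_{2j}}2\,d\sigma_{N,t}\Big|\le\sigma_{N,t}\{s_{2j-1}=s_{2j}\text{ for all }j\le p\}.$$
The right side does not depend on $d$ and tends to $((1+t^2)/2)^p$. So the upper limit is at most $\max\{t^2,((1+t^2)/2)^p\}$. Let $p\to\infty$. ∎

## 3. The realisation theorem

A *system* is a real Banach space $X$ together with vectors $x_k\in X$ and functionals $\varphi_k\in X^*$, $k\in\mathbb N$, such that $\varphi_k(x_l)=\delta_{kl}$ and $X_{00}=\operatorname{span}\{x_k\}$ is dense in $X$. For $\Lambda\subseteq\mathbb N$ put
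$$X_{\max}(\Lambda)=\bigcap_{k\in\Lambda}\ker\varphi_k,\qquad X_{\min}(\Lambda)=\overline{\operatorname{span}}\{x_k:k\notin\Lambda\}=\overline{X_{00}\cap X_{\max}(\Lambda)} .$$
Call $\Lambda$ *regular* if these two spaces coincide.

**Theorem 2.** *For every system there are pairwise disjoint non-empty compact sets $E_0,E_1,E_2,\ldots\subseteq\mathbb D$ with the following property. For every $\Lambda\subseteq\mathbb N$, the set*
$$E_\Lambda=E_0\cup\bigcup_{k\in\Lambda}E_k$$
*is compact, and it is a set of synthesis if and only if $\Lambda$ is regular.*

The proof has four steps.

### Step 1. The sets

Rescale so that $\|x_k\|=1$. Then $\|\varphi_k\|\ge1$. Choose rationals $h_k>0$ with
$$6h_k\|\varphi_k\|^2\le2^{-k},$$
and put $r_k=h_k\|\varphi_k\|<1$.

Let $y_1,y_2,\dots$ enumerate the finite rational combinations of the $x_k$ that have norm at most $1$. They are dense in the unit ball of $X$. By successive approximation, every $x\in X$ can be written as
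$$x=\sum_i c_iy_i,\qquad\sum_i|c_i|\le2\|x\|. \tag{2}$$

Put $t_{0i}=0$, and $t_{ki}=h_k\varphi_k(y_i)$ for $k\ge1$. These numbers are rational, and $|t_{ki}|\le r_k$. For fixed $i$, only finitely many $t_{ki}$ are non-zero. By Lemma 1 we can therefore choose $N_i$, admissible for all $t_{ki}$ with $k\ge0$, such that
$$|\kappa_{N_i,d}(0)|\le 2r_k^2\quad\text{and}\quad|\kappa_{N_i,d}(t_{ki})|\le2r_k^2\qquad\text{whenever }t_{ki}\ne0,\ 2\le d\le N_i/2. \tag{3}$$

The group $\prod_iH_{N_i}$ is isomorphic to $\mathbb D$, and we identify the two. Let $f_i$ be the function $m$ of the $i$-th coordinate. It is a polynomial with $\|f_i\|_{A(\mathbb D)}\le1$. For $k\ge0$ define
$$E_k=\{s:f_i(s)=t_{ki}\text{ for all }i\},\qquad\mu_k=\bigotimes_i\sigma_{N_i,t_{ki}} .$$
Each $E_k$ is compact and carries the probability measure $\mu_k$.

Each $x_k$ equals some $y_i$. Let $g_k$ be the corresponding $f_i$. Then
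$$g_k=h_k\text{ on }E_k,\qquad g_k=0\text{ on }E_l\quad(l\ge0,\ l\ne k). \tag{4}$$
So the sets $E_k$ are disjoint. If $s_n\in E_{k_n}$ and $k_n\to\infty$, then for each $i$ we eventually have $f_i(s_n)=0$. Every limit point of $(s_n)$ thus lies in $E_0$. It follows that every $E_\Lambda$ is compact.

### Step 2. The divided difference operator is bounded

Consider the signed measures
$$D_k=\frac{\mu_k-\mu_0}{h_k},\qquad k\ge1 .$$
A polynomial $u$ depends on finitely many coordinates, so $D_k(u)=0$ for all large $k$. We may therefore define
$$Tu=\sum_kD_k(u)\,x_k\in X_{00}. \tag{5}$$
Since $D_k(f_i)=\varphi_k(y_i)$, we have $Tf_i=y_i$.

**Claim.** *$\|T\gamma\|\le2$ for every character $\gamma$.*

Let $d_i$ be the degree of the $i$-th component of $\gamma$. All but finitely many $d_i$ are zero. Put $a_i=\kappa_{N_i,d_i}(0)$ and
$$q=\sum_{i:\,d_i=1}\Big(\prod_{j\ne i}a_j\Big)y_i\in X_{00}.$$
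Since $a_j=0$ whenever $d_j=1$, every term vanishes unless exactly one $d_i$ equals $1$. Hence $\|q\|\le1$.

Fix $k\ge1$. Let $B=\{i:t_{ki}\ne0\}$ and $b_i=\kappa_{N_i,d_i}(t_{ki})$, so that $b_i=a_i$ for $i\notin B$. Then
$$h_k\,\varphi_k(T\gamma-q)=\prod_ib_i-\prod_ia_i-\sum_{i\in B,\ d_i=1}t_{ki}\prod_{j\ne i}a_j . \tag{6}$$
At least one of the following cases occurs.

* *All $i\in B$ have $d_i=0$.* The two products agree and the sum is empty, so (6) is zero.
* *Exactly one $i\in B$ has $d_i\ne0$, and $d_i=1$.* Then $b_i=t_{ki}$, $a_i=0$, and $b_j=a_j$ for $j\ne i$. Again (6) is zero.
* *At least two $i\in B$ have $d_i=1$.* The first product has modulus at most $r_k^2$. The second product and the sum vanish.
* *Some $l\in B$ has $d_l\ge2$.* By (3), both products have modulus at most $2r_k^2$. The sum has at most one non-zero term, and that term contains the factor $a_l$. So it too has modulus at most $2r_k^2$.

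In every case
$$|\varphi_k(T\gamma-q)|\le 6r_k^2/h_k=6h_k\|\varphi_k\|^2\le2^{-k}.$$
The vector $T\gamma-q$ lies in $X_{00}$, so it equals the finite sum $\sum_k\varphi_k(T\gamma-q)x_k$. Its norm is therefore at most $1$, which proves the claim.

Thus $T$ extends to an operator $T:A(\mathbb D)\to X$ of norm at most $2$. By continuity, $\varphi_k\circ T=D_k$.

For $x\in X$, choose a representation (2) and put $u_x=\sum_ic_if_i$. Then
$$\|u_x\|\le2\|x\|,\qquad Tu_x=x,\qquad u_x=0\text{ on }E_0,\qquad u_x=h_k\varphi_k(x)\text{ on }E_k . \tag{7}$$

### Step 3. Synthesis implies regularity

If a polynomial $u$ vanishes on $E_\Lambda$, then $D_k(u)=0$ for $k\in\Lambda$. By (1) and (5),
$$T(J(E_\Lambda))\subseteq X_{\min}(\Lambda).$$
Let $x\in X_{\max}(\Lambda)$. By (7), $u_x\in I(E_\Lambda)$. If $E_\Lambda$ is a set of synthesis, it follows that $x=Tu_x\in X_{\min}(\Lambda)$.

### Step 4. Regularity implies synthesis

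Suppose that $\Lambda$ is regular, and write $I=I(E_\Lambda)$ and $J=J(E_\Lambda)$.

The compact group $\prod_i\operatorname{Sym}(N_i)$ acts on $\mathbb D$ by automorphisms, and each $E_k$ is an orbit. For $n\ge0$, let $R_nu$ be the average of $u$ over the subgroup $\prod_{i>n}\operatorname{Sym}(N_i)$.

The map $R_n$ sends a character to a finite average of characters. It is therefore a contractive projection on $A(\mathbb D)$ that preserves polynomials. It also preserves $I$. Moreover $R_nu\to u$ for every $u$, since this holds for polynomials.

Call $u$ *symmetric* if $R_0u=u$. A symmetric function is constant on each $E_k$, and is a limit of symmetric polynomials.

*Symmetric elements of $I$ lie in $J$.* Let $\pi:A(\mathbb D)\to A(\mathbb D)/J$ be the quotient map. Define a linear map $\rho$ on $X_{00}$ by $\rho(x_k)=\pi(g_k)$. By (4), $\rho(x_k)=0$ for $k\notin\Lambda$.

If $u$ is a symmetric polynomial, then by (4) the polynomial
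$$u-\mu_0(u)1-\sum_kD_k(u)g_k$$
vanishes on every $E_l$, $l\geq0$. Hence
$$\pi(u)=\mu_0(u)\pi(1)+\rho(Tu). \tag{8}$$
Taking $u=f_i$ gives $\|\rho(y_i)\|=\|\pi(f_i)\|\le1$.

For each $n$, the $y_i$ lying in $\operatorname{span}\{x_1,\dots,x_n\}$ are dense in the unit ball of this finite-dimensional space. So $\rho$ is contractive on $X_{00}$. It extends to a contraction on $X$ that vanishes on $X_{\min}(\Lambda)$. By continuity, (8) holds for every symmetric $u\in A(\mathbb D)$.

Now let $u\in I$ be symmetric. Then $\mu_0(u)=0$, and $\varphi_k(Tu)=D_k(u)=0$ for $k\in\Lambda$. Thus $Tu\in X_{\max}(\Lambda)=X_{\min}(\Lambda)$, and (8) gives $u\in J$.

*All elements of $I$ lie in $J$.* Since $R_nu\to u$, it suffices to treat $u\in I$ with $u=R_nu$ for some $n$. For $z\in\prod_{i\le n}H_{N_i}$, let $C_z$ be the corresponding cylinder set.

The function $R_0(1_{C_z}u)$ is symmetric and belongs to $I$, so it belongs to $J$. On $C_z$ it equals $c_zu$, where $c_z>0$ is the proportion of elements of $\prod_{i\le n}\operatorname{Sym}(N_i)$ that fix $z$. As $J$ is an ideal,
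$$u=\sum_zc_z^{-1}\,1_{C_z}\,R_0(1_{C_z}u)\in J .$$
This proves Theorem 2. ∎

**Remark 3.** The map $x\mapsto(h_k\varphi_k(x))_{k\in\Lambda}$ induces a bounded operator $\Phi:X/X_{\min}(\Lambda)\to c_0(\Lambda)$, whose kernel is $X_{\max}(\Lambda)/X_{\min}(\Lambda)$. On finitely supported sequences in $c_0(\Lambda)$, consider the division operator
$$(c_k)\longmapsto\sum_k\frac{c_k}{h_k}x_k+X_{\min}(\Lambda).$$
The closure of its graph is $\{(\Phi v,v):v\in X/X_{\min}(\Lambda)\}$. So Theorem 2 says that $E_\Lambda$ is a set of synthesis exactly when this operator is closable.

## 4. Counterexamples in the Cantor group

### 4.1. The union of two sets

Let $X$ be the space of real sequences $\xi$ with $\|\xi\|=\sum_k2^{-k}|\xi_k|<\infty$. Put
$$\varphi_k(\xi)=\xi_k-\xi_{k+1},\qquad x_k=(\underbrace{1,\dots,1}_{k},0,0,\dots).$$
This is a system, and $X_{00}$ consists of the finitely supported sequences.

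The set $\mathbb N$ is not regular, because $X_{\min}(\mathbb N)=0$ while $X_{\max}(\mathbb N)$ contains the constant sequences.

Every $\Lambda$ with infinite complement is regular. Indeed, if $\xi\in X_{\max}(\Lambda)$ and $n\notin\Lambda$, then $(\xi_1,\dots,\xi_n,0,\dots)\in X_{\max}(\Lambda)$, and these truncations converge to $\xi$.

By Theorem 2, **$E_{\{1,3,5,\dots\}}$ and $E_{\{2,4,6,\dots\}}$ are sets of synthesis, and their union $E_{\mathbb N}$ is not.**

### 4.2. Arbitrary patterns

Fix a non-empty $M\subseteq\{1,\dots,n\}$. With $X$ as in §4.1, let
$$X^M=X\oplus\bigoplus_{j\in\{1,\dots,n\}\setminus M}\ell^1,$$
and write its elements as $(\xi,(\eta^j)_{j\notin M})$. We use two kinds of functionals, and give each functional a colour in $\{1,\dots,n\}$.

* The functionals $\xi_k-\xi_{k+1}$ receive colours from $M$, each colour being used infinitely often.
* For $j\notin M$, the functionals $\xi_k-\eta^j_k$ receive colour $j$.

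Together these functionals map the finitely supported vectors bijectively onto the finitely supported scalar families. The inverse images of the unit vectors therefore complete them to a system, whose space $X^M_{00}$ consists of the finitely supported vectors.

Let $M'$ be a set of colours, and call a vector a *solution* if all functionals with colour in $M'$ annihilate it. The corresponding index set is regular exactly when the finitely supported solutions are dense among all solutions.

* If $M\not\subseteq M'$, truncate all the sequences after a place $k$ for which $\xi_k-\xi_{k+1}$ has colour in $M\setminus M'$. This preserves solutions, and $k$ can be arbitrarily large. So density holds.
* If $M\subsetneq M'$, then in any solution $\xi$ is constant and equals some $\eta^j\in\ell^1$. Thus $\xi=0$, every truncation is a solution, and density holds.
* If $M'=M$, every finitely supported solution has $\xi=0$, whereas $\xi\equiv1$, $\eta^j=0$ is a solution. So density fails.

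Given $\mathcal F\neq\emptyset$, take the direct sum of these systems over $M\in\mathcal F$. Let $\Lambda_j$ be the set of indices of colour $j$. The minimal and maximal spaces split over this finite sum, so $\bigcup_{j\in M'}\Lambda_j$ fails to be regular exactly when $M'\in\mathcal F$.

The sets $E_{\Lambda_j}$ prove Theorem A(2) for $\mathbb D$. If $\mathcal F=\emptyset$, take all the sets equal to one set of synthesis.

### 4.3. Products

We use three classical results.

* There is a separable real Banach space $Z$ without the approximation property (Enflo [En]).
* For such a $Z$ there are $z_n\in Z$ and $z_n^*\in Z^*$ with $\sum\|z_n^*\|\|z_n\|<\infty$, such that $\sum z_n^*(z)z_n=0$ for all $z\in Z$ but $\sum z_n^*(z_n)\ne0$ (Grothendieck; see [LiT, §1.e]).
* Every infinite-dimensional separable Banach space carries a system whose functionals separate points (Markushevich; see [LiT, §1.f]).

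**Proposition 4.** *There are a set of synthesis $E\subseteq\mathbb D$, a function $w\in I(E\times E)$, and a bounded functional $S$ on $A(\mathbb D^2)$ such that $S$ annihilates $J(E\times E)$ and $S(w)\ne0$. In particular, $E\times E$ is not a set of synthesis.*

*Proof.* Let $Y\subseteq Z^*$ be the closed span of the $z_n^*$, and let $X=Y\oplus Z$. Put $v_n=(z_n^*,0)$ and $v_n'=(0,z_n)$. Define a bounded bilinear form on $X$ by $\beta((y,z),(y',z'))=y(z')$. Then
$$\sum_n\beta(v_n,v_n')\ne0,\qquad\sum_n\varphi(v_n)\psi(v_n')=0\quad\text{for all }\varphi,\psi\in X^*. \tag{9}$$
For the second identity, note that $\sum_n\psi(v'_n)z_n^*$ converges in norm and vanishes at every $z\in Z$.

Choose a system in $X$ whose functionals separate points. Then $\mathbb N$ is regular, so the set $E=E_{\mathbb N}$ of Section 3 is a set of synthesis. With the notation of (7), let
$$w=\sum_nu_{v_n}\otimes u_{v_n'}\in A(\mathbb D^2).$$
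The series converges absolutely. By (7) and (9), $w$ vanishes on every $E_k\times E_l$ with $k,l\ge0$.

The formula $S(\gamma\otimes\gamma')=\beta(T\gamma,T\gamma')$ is uniformly bounded on characters. It therefore defines a bounded functional on $A(\mathbb D^2)$, and $S(u\otimes u')=\beta(Tu,Tu')$. By (7) and (9), $S(w)\ne0$.

For a polynomial $p$ on $\mathbb D^2$, (5) gives the finite sum
$$S(p)=\sum_{k,l}(D_k\otimes D_l)(p)\,\beta(x_k,x_l).$$
Each measure $D_k\otimes D_l$ is carried by $E\times E$. By (1), applied to $\mathbb D^2\cong\mathbb D$, the functional $S$ annihilates $J(E\times E)$. ∎

## 5. Transfer to other groups

We return to complex scalars. The material in this section is essentially due to Varopoulos [Va]; see also [Sa]. We include proofs in the form we need.

Let $G$ be a non-discrete locally compact abelian group. By [Ru, Theorems 2.5.5 and 5.2.2], $G$ contains a Cantor set $K$ which is a Kronecker set or a set of type $K_q$. In either case there is a closed subgroup $\Omega\ne\{1\}$ of $\mathbb T$ such that the restrictions to $K$ of the characters of $G$ form a uniformly dense subset of $C(K,\Omega)$.

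Split $K$ into two disjoint Cantor sets, and parametrise them by homeomorphisms $a$ and $b$ defined on $\mathbb D$. Put
$$\theta(s,t)=a(s)+b(t),\qquad L=\theta(\mathbb D^2).$$
For a character $\chi$ of $G$ we have $\chi\circ\theta=(\chi\circ a)\otimes(\chi\circ b)$. These functions approximate every $f\otimes g$ with $f,g\in C(\mathbb D,\Omega)$. So they separate points, and $\theta$ is injective.

Let $V=C(\mathbb D)\hat\otimes C(\mathbb D)$ be the projective tensor product, regarded as an algebra of functions on $\mathbb D^2$. Locally constant functions are dense in $V$. Integration over the dual group shows that $u\mapsto u\circ\theta$ is a contraction from $A(G)$ to $V$.

Let $\mathcal B=A(G)/J(L)$, and write $[u]$ for the class of $u$. Let $p$ be locally constant on $\mathbb D^2$. By regularity of $A(G)$, there is a compactly supported $\tilde p\in A(G)$ which is locally constant near $L$ and satisfies $\tilde p\circ\theta=p$. The class $\iota(p)=[\tilde p]$ does not depend on the choice of $\tilde p$.

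**Lemma 5.** *The map $\iota$ extends to a Banach space isomorphism $V\to\mathcal B$, with inverse $[u]\mapsto u\circ\theta$.*

*Proof.* Fix a compactly supported $e\in A(G)$ equal to $1$ near $L$, and let $c=\|e\|$. For $v$ in the Fourier–Stieltjes algebra $B(G)$, put $[v]=[ve]$. Then $\|[v]\|\le c\|v\|_{B(G)}$.

Points are sets of synthesis in $\mathbb T$. So for each $\varepsilon>0$ there are $\delta>0$ and $\psi\in A(\mathbb T)$ with $\|\psi\|<\varepsilon$ and $\psi(z)=z-1$ for $|z-1|<\delta$. Considering $\chi'\cdot\psi(\chi\overline{\chi'})$ gives the following.

(∗) If $\chi,\chi'$ are unimodular multiples of characters, then on the open set $\{|\chi-\chi'|<\delta\}$ the function $\chi-\chi'$ agrees with an element of $B(G)$ of norm less than $\varepsilon$.

Let $f,g:\mathbb D\to\Omega$ be locally constant. Choose characters $\chi_n$ with $\chi_n\circ a\to f$ and $\chi_n\circ b\to g$ uniformly. For each of the finitely many values $\zeta$ of $f\otimes g$, let $e_\zeta=\iota(1_{\{f\otimes g=\zeta\}})$. By (∗), for large $n$,
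$$\|([\chi_n]-\zeta)e_\zeta\|\le c\varepsilon\|e_\zeta\|.$$
Summing over $\zeta$, and using that $\varepsilon$ is arbitrary, gives $[\chi_n]\to\iota(f\otimes g)$. In particular, $\|\iota(f\otimes g)\|\le c$.

Fix $\omega\in\Omega\setminus\{1\}$. The indicator of a clopen set has the form $(f-1)/(\omega-1)$ with $f$ locally constant and $\Omega$-valued. Every locally constant function with values in $[0,1]$ is a convex combination of such indicators. Hence, for some constant $C$,
$$\|\iota(f\otimes g)\|\le C\|f\|_\infty\|g\|_\infty$$
for all locally constant complex $f,g$. So $\iota$ extends boundedly to $V$.

Now let $\chi$ be a character. Take locally constant $\Omega$-valued $f,g$ uniformly close to $\chi\circ a$ and $\chi\circ b$, and take $\chi_n$ as above. If the approximation is close enough, then $|\chi_n-\chi|<\delta$ on $L$ for large $n$. By (∗), $\|[\chi_n]-[\chi]\|\le c\varepsilon$, and hence $\|\iota(f\otimes g)-[\chi]\|\le c\varepsilon$.

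It follows that $\iota(\chi\circ\theta)=[\chi]$. Integrating over the dual group gives $\iota(u\circ\theta)=[u]$ for all $u\in A(G)$. The other composition is the identity on locally constant functions, and therefore on $V$. ∎

For closed $E\subseteq\mathbb D$, put
$$E^*=\{(s,t):st\in E\},\qquad E^\sharp=\theta(E^*).$$
The set $E^\sharp$ is compact, and $E\mapsto E^\sharp$ preserves unions.

**Proposition 6.** *The set $E$ is of synthesis if and only if $E^\sharp$ is. If $E^\sharp\times E^\sharp$ is a set of synthesis, then so is $E\times E$.*

*Proof.* Suppose that $E$ is of synthesis. Let $u\in I(E^\sharp)$ and $v=u\circ\theta\in V$. For a character $\gamma$ of $\mathbb D$,
$$\int v(sz,tz)\gamma(z)\,dz=\gamma(s)\,v_\gamma(st),\qquad\text{where }v_\gamma(x)=\int v(z,xz)\gamma(z)\,dz. \tag{10}$$
Since $\|f*g\|_{A(\mathbb D)}\le\|f\|_2\|g\|_2$, we have $v_\gamma\in A(\mathbb D)$, with norm at most $\|v\|_V$. Also $v_\gamma$ vanishes on $E$.

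Composition with $(s,t)\mapsto st$ is a contraction from $A(\mathbb D)$ to $V$. So by synthesis and (1), each function $\gamma(s)v_\gamma(st)$ is a limit in $V$ of locally constant functions vanishing on $E^*$.

The average of $v(sz,tz)$ over $z$ in an open subgroup is a finite sum of functions (10). These averages tend to $v$ in $V$ as the subgroup shrinks. Thus $v=\lim p_n$, with $p_n$ locally constant and zero on $E^*$.

Then $\tilde p_n\in j(E^\sharp)$, and Lemma 5 gives $[u]=\lim[\tilde p_n]$. Since $J(L)\subseteq J(E^\sharp)$, we conclude that $u\in J(E^\sharp)$.

For the converse, define a contraction $P:A(G)\to A(\mathbb D)$ by
$$Pu(x)=\int u(\theta(z,xz))\,dz.$$
By Lemma 5, the functions $\gamma\otimes\gamma$ have uniformly bounded preimages in $A(G)$. As $A(\mathbb D)$ is the $\ell^1$-span of its characters, these define a bounded operator $W:A(\mathbb D)\to A(G)$ with $(Wv)(\theta(s,t))=v(st)$. We have
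$$PW=\mathrm{id},\qquad W(I(E))\subseteq I(E^\sharp),\qquad P(j(E^\sharp))\subseteq j(E),$$
the last inclusion by compactness of $\mathbb D$. So $I(E^\sharp)=J(E^\sharp)$ implies $I(E)=J(E)$.

Finally, $A(G\times G)=A(G)\hat\otimes A(G)$, and likewise for $\mathbb D$. The operators $P\otimes P$ and $W\otimes W$ are given by the same formulas in each variable. They therefore satisfy the same three relations for $E\times E$ and $E^\sharp\times E^\sharp$, which proves the last assertion. ∎

**Proof of Theorem A.** Applying Proposition 6 to the sets of Section 4 gives everything except the assertion about Ditkin sets.

Suppose that $F_1$ in part (1) were a Ditkin set. Let $u\in I(F_1\cup F_2)$ and $\varepsilon>0$. Choose $v\in j(F_1)$ with $\|u-uv\|<\varepsilon$. Since $F_2$ is of synthesis, choose $u'\in j(F_2)$ with $\|u-u'\|\|v\|<\varepsilon$. Then $u'v\in j(F_1\cup F_2)$ and $\|u-u'v\|<2\varepsilon$. So $F_1\cup F_2$ would be of synthesis, a contradiction. The same argument applies to $F_2$. ∎

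**Corollary 7.** *Theorem A holds for the Fourier algebra of every non-discrete locally compact group $G$.*

*Proof.* The group $G$ has a closed non-discrete abelian subgroup $H$. If the identity component is non-trivial, take the closure of a non-trivial one-parameter subgroup. Otherwise $G$ has an infinite compact open subgroup. Every infinite compact group has an infinite abelian subgroup [Ze], and we take its closure.

By the injection theorem [KL], a closed subset of a closed subgroup is of synthesis for the subgroup if and only if it is of synthesis for the whole group. Apply this to $H\subseteq G$ and to $H\times H\subseteq G\times G$. The argument about Ditkin sets is unchanged. ∎

## 6. Proof of Theorem B

A closed set $E\subseteq\mathbb D$ is of spectral synthesis if and only if $E^*$ is of operator synthesis with respect to Haar measure [Fr, SpT]. The same holds in $\mathbb D^2$. The map $E\mapsto E^*$ preserves unions, and it preserves products up to reordering the coordinates. So the first assertion follows from Section 4.

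For the remaining assertions, take $E,w,S$ from Proposition 4, and extend $S$ complex-linearly. Let $H=L^2(\mathbb D)$, and let $P_\alpha$ be multiplication by $1_\alpha$. Call a pair $(\alpha,\beta)$ of clopen sets *free* if $\alpha\beta\cap E=\emptyset$. Put
$$\mathfrak M=\{R\in B(H):P_\alpha RP_\beta=0\text{ for all free pairs }(\alpha,\beta)\}.$$
This is a weak\* closed bimodule over the masa $L^\infty(\mathbb D)$. Property $S_\sigma$ for $\mathfrak M$ would imply (see [ET, §2])
$$\mathfrak M\,\bar\otimes\,\mathfrak M=(\mathfrak M\,\bar\otimes\,B(H))\cap(B(H)\,\bar\otimes\,\mathfrak M). \tag{11}$$

Let $C$ be the bounded operator on $H\otimes H=L^2(\mathbb D^2)$ given on characters by $C\chi=S(\chi)\chi$.

**The operator $C$ belongs to the right side of (11).** For polynomials $\xi,\eta$ we have $\langle C\xi,\eta\rangle=S(\xi*\bar\eta)$. Let $(\alpha,\beta)$ be free, with $\xi$ supported in $\beta\times\mathbb D$ and $\eta$ supported in $\alpha\times\mathbb D$. Then $\xi*\bar\eta$ is a polynomial vanishing on $E\times E$, so $S$ annihilates it. Arguing likewise in the second variable, we get
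$$(P_\alpha\otimes1)C(P_\beta\otimes1)=0=(1\otimes P_\alpha)C(1\otimes P_\beta). \tag{12}$$
Thus, when $C$ is written as an operator matrix with respect to a basis of either factor, all its entries lie in $\mathfrak M$. This proves the assertion.

**The operator $C$ does not belong to the left side of (11).** Write $w=\sum_\chi\hat w(\chi)\chi$, and define a weak\* continuous functional on $B(H\otimes H)$ by
$$\tau(Q)=\sum_\chi\hat w(\chi)\langle Q\chi,\chi\rangle .$$
Then $\tau(C)=S(w)\ne0$.

For $R\in\mathfrak M$, define a bounded functional $S_R$ on $A(\mathbb D)$ by $S_R(\gamma)=\langle R\gamma,\gamma\rangle$. Let $U$ be an open subgroup, of Haar measure $|U|$, and let $xU$ be a coset disjoint from $E$. Orthogonality of the characters of $\mathbb D/U$ gives
$$S_R(1_{xU})=|U|\sum_{\gamma\in U^\perp}\gamma(x)\langle R\gamma,\gamma\rangle=\sum_{\beta\in\mathbb D/U}\langle R1_\beta,1_{x\beta}\rangle=0,$$
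because each pair $(x\beta,\beta)$ is free. By (1), $S_R$ annihilates $J(E)=I(E)$.

Let $R,R'\in\mathfrak M$. The function $s\mapsto S_{R'}(w(s,\cdot))$ belongs to $A(\mathbb D)$. It vanishes on $E$, since $w(s,\cdot)\in I(E)$ for $s\in E$. So $S_R$ annihilates it, which says that $\tau(R\otimes R')=0$.

Hence $\tau$ vanishes on $\mathfrak M\bar\otimes\mathfrak M$, and $C\notin\mathfrak M\bar\otimes\mathfrak M$. Thus $\mathfrak M$ fails $S_\sigma$.

**The lattice.** Let $H_1,H_2$ be copies of $H$. Let $\mathcal L$ be the subspace lattice on $H_1\oplus H_2$ generated by the commuting projections
$$e_{\alpha,\beta}=(1-P_\alpha)\oplus P_\beta,\qquad(\alpha,\beta)\text{ free}.$$
The corner $H_2\to H_1$ of any element of $\operatorname{Alg}\mathcal L$ lies in $\mathfrak M$. Consequently, the corner $H_2\otimes H_2\to H_1\otimes H_1$ of any element of $\operatorname{Alg}\mathcal L\,\bar\otimes\operatorname{Alg}\mathcal L$ lies in $\mathfrak M\bar\otimes\mathfrak M$.

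Let $\tilde C$ have $C$ in this corner and zeros elsewhere. Then $\tilde C\notin\operatorname{Alg}\mathcal L\,\bar\otimes\operatorname{Alg}\mathcal L$. By (12), however, $\tilde C$ leaves invariant every $e_{\alpha,\beta}\otimes1$ and every $1\otimes e_{\alpha,\beta}$. These projections generate $\mathcal L\otimes\mathcal L$, so $\tilde C\in\operatorname{Alg}(\mathcal L\otimes\mathcal L)$. ∎

## References

[At] A. Atzmon, *On the union of sets of synthesis and Ditkin's condition in regular Banach algebras*, Bull. Amer. Math. Soc. 2 (1980), 317–320.

[En] P. Enflo, *A counterexample to the approximation problem in Banach spaces*, Acta Math. 130 (1973), 309–317.

[ET] G. K. Eleftherakis and I. G. Todorov, *Operator synthesis and tensor products*, arXiv:1301.3640.

[Fr] J. Froelich, *Compact operators, invariant subspaces and spectral synthesis*, J. Funct. Anal. 81 (1988), 1–37.

[GHL] F. Gilfeather, A. Hopenwasser and D. Larson, *Reflexive algebras with finite width lattices: tensor products, cohomology, compact perturbations*, J. Funct. Anal. 55 (1984), 176–199.

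[HK] A. Hopenwasser and J. Kraus, *Tensor products of reflexive algebras II*, J. London Math. Soc. (2) 28 (1983), 359–362.

[KL] E. Kaniuth and A. T. Lau, *Spectral synthesis for A(G) and subspaces of VN(G)*, Proc. Amer. Math. Soc. 129 (2001), 3253–3263.

[Kr] J. Kraus, *The slice map problem and approximation properties*, J. Funct. Anal. 102 (1991), 116–155.

[LiT] J. Lindenstrauss and L. Tzafriri, *Classical Banach Spaces I*, Springer, 1977.

[LuT] J. Ludwig and L. Turowska, *On the structure of spectral sets*, arXiv:2412.06584.

[MP] T. K. Muraleedharan and K. Parthasarathy, *On unions and intersections of sets of synthesis*, Proc. Amer. Math. Soc. 123 (1995), 1213–1216.

[Ru] W. Rudin, *Fourier Analysis on Groups*, Interscience, 1962.

[Sa] S. Saeki, *Spectral synthesis for the Kronecker sets*, J. Math. Soc. Japan 21 (1969), 549–563.

[SpT] N. Spronk and L. Turowska, *Spectral synthesis and operator synthesis for compact groups*, J. London Math. Soc. (2) 66 (2002), 361–376.

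[ST] V. S. Shulman and L. Turowska, *Operator synthesis. I. Synthetic sets, bilattices and tensor algebras*, J. Funct. Anal. 209 (2004), 293–331.

[STT] V. S. Shulman, I. G. Todorov and L. Turowska, *Closable multipliers*, arXiv preprint, January 2010; Integral Equations Operator Theory 69 (2011), 29–62.

[Va] N. Th. Varopoulos, *Tensor algebras and harmonic analysis*, Acta Math. 119 (1967), 51–112.

[Ze] E. I. Zelmanov, *On periodic compact groups*, Israel J. Math. 77 (1992), 83–95.
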